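# Weak Δ-systems in families of subexponential size, and approximate duality with the optimal exponent

Claude

*Autonomous unpublished manuscript*

**Abstract.** Erdős and Szemerédi asked in 1978 how large a family of subsets of $[n]$ can be if it contains no $r$ sets whose pairwise intersections all have the same size. All previous upper bounds were exponential, the best being $(1.8367\ldots+o(1))^n$ for $r=3$. We prove the bound $2^{n^{1-c}}$ for every fixed $r$, with an absolute constant $c>0$. This is best possible apart from the value of $c$. Our methods also prove the square-root approximate duality conjecture up to an arbitrarily small loss in the exponent, and give a bound $2^{O(n^{1-c})}$ for matching vector families over any fixed modulus.

## 1. Introduction

### 1.1 The Erdős–Szemerédi problem

Distinct sets form a *weak Δ-system* if all their pairwise intersections have the same size. For $r\ge3$, let $G_r(n)$ be the largest size of a family of subsets of $[n]$ with no weak Δ-system of $r$ sets. Erdős and Szemerédi [ES] asked for the growth rate of $G_r(n)$; see also [Ch, Problem 94]. The best previous results are as follows.

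- Frankl and Rödl [FR] proved $G_r(n)\le(2-\varepsilon_r)^n$.
- Bucić, He and Lee [BHL] recently proved the bound $3(2-\frac1{16r^3})^n$, even when only sunflowers are forbidden.
- Naslund [N] proved $G_3(n)\le(1.8367\ldots+o(1))^n$.
- Kostochka and Rödl [KR] proved $G_r(n)\ge 2^{\Omega((n\log n)^{1/3})}$.

These results leave open whether the growth is exponential. We show that it is not.

**Theorem 1.** There is an absolute constant $c>0$ such that, for all large $n$, every family of at least $2^{n^{1-c}}$ subsets of $[n]$ contains a weak Δ-system of at least $n^c$ sets, all of the same size.

Thus $G_r(n)^{1/n}\to1$ for every $r\ge 3$. Together with [KR], this gives $\log\log G_r(n)=\Theta(\log n)$. We do not determine the best value of $c$.

### 1.2 Approximate duality and matching vectors

Suppose that $A,B\subseteq\mathbb F_2^n$ satisfy
$$\big|\mathbb E_{a\in A,\,b\in B}(-1)^{\langle a,b\rangle}\big|\ge2^{-L},\qquad 1\le L\le n. \tag{1}$$
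The approximate duality problem of Ben-Sasson and Ron-Zewi [BR] asks for large subsets of $A$ and $B$ between which the inner product is constant. The square-root conjecture (see [Lo]) predicts subsets of relative density $2^{-O(\sqrt{nL})}$.

For $L\le\sqrt n$, Ben-Sasson, Lovett and Ron-Zewi [BLR] obtained density $2^{-O(n/\log n)}$ from the polynomial Freiman–Ruzsa conjecture, which is now a theorem [GGMT1, GGMT2]. To our knowledge this was the best bound in that range.

**Theorem 2.** For every $\eta>0$ there is $C_\eta$ with the following property. If (1) holds, then the inner product is constant on $A'\times B'$ for some $A'\subseteq A$ and $B'\subseteq B$ with
$$\frac{|A'|}{|A|},\ \frac{|B'|}{|B|}\ \ge\ 2^{-C_\eta\sqrt{nL}\,(n/L)^\eta}.$$

We do not prove the case $\eta=0$. The following standard example shows that the exponent $1/2$ is optimal. Let $A=B$ consist of all vectors of weight $w=\lfloor\sqrt n/2\rfloor$, so that (1) holds with $L=1$. One of $A',B'$ must lie in an affine subspace of dimension at most $n/2$. Such a subspace projects injectively onto some $\lfloor n/2\rfloor$ coordinates, so it contains at most a $(w+1)2^{-w}$ fraction of $A$.

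A *matching vector family* in $\mathbb Z_m^n$ is a list of pairs of vectors $(u_i,v_i)$ such that $\langle u_i,v_j\rangle=0$ if and only if $i=j$. Bhowmick, Dvir and Lovett [BDL], combined with [GGMT2], bound its size by $2^{O_m(n/\log n)}$. The bound $2^{O_m(\sqrt{n\log n})}$ is known for the special class of 3-restricted families [MV].

**Theorem 3.** For every $m\ge 2$ there is $c_m>0$ such that every matching vector family in $\mathbb Z_m^n$ has size at most $2^{O_m(n^{1-c_m})}$.

### 1.3 Method and credit

Our proof of Theorem 1 has some resemblance to an argument of Keevash and Long [KL]. They take a modular intersection theorem that holds in *every* sufficiently dense family, and turn it into exact intersection patterns by passing to common neighbourhoods, using dependent random choice. This gives bounds $q^{(1-\delta)n}$ in $[q]^n$, with $\delta$ independent of $q$, for forbidden distances and weak sunflowers. Their argument needs the family to be dense in a product space.

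Our families are far too sparse for that. We pass to a well-chosen subfamily $E$, and prove a modular intersection theorem for all dense subsets of $E$ (Proposition 7). Its proof begins with dependent random choice. We then apply it in successive common neighbourhoods.

Several ideas are borrowed.

- Lemma 4 is a weighted Balog–Szemerédi–Gowers lemma, proved as in [SSV].
- Lemma 5 follows the flattening strategy of [BG], with a covering argument for dilates in the spirit of [Bu].
- Lemma 6 uses Bourgain's amplification [Bo].
- Passing to spread subfamilies is modelled on [ALWZ].
- Section 5, needed only for Theorem 2, adapts Cohen's approach to moderate doubling [Co] and the endgame of [GGMT1] to variables that are only nearly independent.

### 1.4 Notation and quoted results

Logarithms are to base 2, groups are finite and abelian, and measures are probability measures. We write $\|\mu\|^2=\sum_x\mu(x)^2$. We use the following results; see [TV] for the first two.

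- **Plünnecke–Ruzsa.** If $|S-S|\le T|S|$, then $|kS-lS|\le T^{k+l}|S|$.
- **Ruzsa covering.** If $|Y+S|\le T|S|$, then $Y$ is covered by at most $T$ translates of $S-S$.
- **PFR** [GGMT2]. If $mG=0$ and $S\subseteq G$ is nonempty with $|S+S|\le T|S|$, then $S$ is covered by $(2T)^{O_m(1)}$ cosets of a subgroup of size at most $|S|$.

Two entropic results are quoted in Section 5.

## 2. Spread measures mix quickly

A measure $\mu$ on $G$ is *$(\alpha,b)$-spread* if
$$\mu(x+V)\le2^b[G:V]^{-\alpha}$$
for every subgroup $V$ and every $x\in G$. It is *$\alpha$-spread* if this holds with $b=0$. Spreadness is preserved by passing to a quotient group and by convolving with any measure.

**Lemma 4.** Let $\mu$ be symmetric, let $s=\|\mu\|^2$, and let $T\ge2$. If $\|\mu*\mu\|^2\ge s/T$, then there is a set $S$ with
$$\mu(S)\ge T^{-O(1)},\qquad |S|\le T^{O(1)}/s,\qquad |S-S|\le T^{O(1)}|S|.$$

*Proof.* Let $P=\{z:\mu*\mu(z)\ge s/(2T)\}$. Then $P=-P$ and $|P|\le2T/s$. Since $\mu*\mu\le s$ pointwise, the hypothesis gives $(\mu*\mu)(P)\ge1/(2T)$.

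Call $x$ *light* if $\mu(x)\le8Ts$. The other points have total mass at most $1/(8T)$. Join two light points $x,y$ if $x-y\in P$, allowing loops. The edges have $\mu\otimes\mu$-measure at least $\delta=1/(4T)$.

Call a pair *bad* if its common neighbourhood has mass less than $\delta^2/20$. Choose $z\sim\mu$, let $N$ be its neighbourhood, and let $\beta$ be the measure of the bad pairs in $N\times N$. Then $\mathbb E\mu(N)^2\ge\delta^2$ and $\mathbb E\beta\le\delta^2/20$. So we can fix $z$ with $\mu(N)^2-10\beta\ge\delta^2/2$.

Let $S$ consist of those $x\in N$ whose bad partners in $N$ have mass at most $\mu(N)/4$. Then $\mu(S)\ge0.6\mu(N)\ge\delta/4$. The points of $S$ are light, so $|S|\ge T^{-O(1)}/s$.

For $x,x'\in S$, the points of $N$ that are bad with neither have mass at least $\delta/4$. Hence the triples $(u,v,w)$ for which $x,u,v,w,x'$ is a walk have measure at least $\delta^5/1600$. There are therefore at least $T^{-O(1)}s^{-3}$ such triples. They give distinct representations of $x-x'$ as an ordered sum of four elements of $P$. Thus $|S-S|\le T^{O(1)}s^3|P|^4\le T^{O(1)}/s$. ∎

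In the rest of this section and in Section 3, $m\ge2$ is fixed and implied constants may depend on $m$. We let $Q=m^a$ with $a\ge1$, and $0<\alpha\le1$.

**Lemma 5.** Suppose that $QG=0$ and that $\mu$ is symmetric and $\alpha$-spread on $G$. Then, for some positive integer $K\le(Q/\alpha)^{O(1)}$,
$$\|\mu^{*K}\|^2\le2^K|G|^{-4/5}. \tag{2}$$

Convolution does not increase $\|\cdot\|$, so (2) remains true when $K$ is increased.

*Proof.* **Step 1: groups with $mG=0$.** We claim that there is $\gamma=\gamma(m)\in(0,1)$ with the following property. If $\mu$ is symmetric and $(\beta,b)$-spread, where $0<\beta\le0.9$ and $b\ge1$, then $\mu^{*4}$ is $((1+\gamma)\beta,\,2b/\gamma)$-spread.

The hypothesis passes to quotients, and $\mu^{*4}\le\|\mu*\mu\|^2$ pointwise. So it suffices to prove
$$\|\mu*\mu\|^2\le2^{2b/\gamma-(1+\gamma)\beta d},\qquad\text{where } d=\log|G|.$$
Suppose this fails. The left side is at most 1, so $b<\gamma\beta d$. Put $T=2^{\gamma\beta d}\ge2^b$ and $s=\|\mu\|^2$. Spreadness gives $s\le2^{b-\beta d}$, so $\|\mu*\mu\|^2\ge s/T$. Also $s\ge\|\mu*\mu\|^2\ge2^{-(1+\gamma)\beta d}$.

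By Lemma 4, Plünnecke–Ruzsa and PFR, there is a coset $x+V$ with
$$\mu(x+V)\ge T^{-C},\qquad |V|\le T^C/s\le2^{(1+(C+1)\gamma)\beta d},$$
where $C=C(m)$. Choose $\gamma$ so that $(C+1)\gamma<1/20$. Then $\log|V|\le0.95d$, and spreadness gives $\mu(x+V)\le T2^{-\beta d/20}<T^{-C}$. This contradiction proves the claim.

Apply the claim $O(\log(2/\alpha))$ times. For $\alpha$-spread $\mu$, we find that $\mu^{*K_0}$ is $(0.9,b)$-spread, with $1\le K_0,b\le(2/\alpha)^{O(1)}$.

**Step 2: the general case.** Apply Step 1 to the image of $\mu$ in $G/mG$, obtaining $K_0$ and $b$. Put $d=\log|G|$ and $J=C'a$, where $C'=C'(m)$ is a large integer. We prove (2) with $K=2^JK_0\lceil b\rceil$. It is trivial if $d<Jb$, so assume that $T:=2^{d/J}\ge2^b$.

Let $\nu_i=\mu^{*2^iK_0}$ and $s_i=\|\nu_i\|^2\in[2^{-d},1]$. Some $0\le i<J$ has $s_{i+1}\ge s_i/T$. Apply Lemma 4 to $\nu_i$ to obtain $S$, and put $D=S-S$.

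Write $m\cdot D=\{mx:x\in D\}$. By Plünnecke–Ruzsa and Ruzsa covering, $D+m\cdot D\subseteq X+D$ for some $X$ with $|X|\le T^{O(1)}$. Define $E_1=D$ and $E_{j+1}=D+m\cdot E_j$. By induction, $E_j$ is covered by $|X|^{j-1}$ translates of $D$. Hence
$$|E_a|\le T^{O(a)}/s_i.$$

For $0\le j<a$, let $G_j=m^jG/m^{j+1}G$. Multiplication by $m^j$ induces a surjection $G\to G_j$ that factors through $G/mG$. So the image of $S$, and hence that of $D$, has size at least
$$\nu_i(S)\,2^{-b}|G_j|^{0.9}\ge T^{-O(1)}|G_j|^{0.9}.$$
Choose $D_j\subseteq D$ containing one representative of each point of the image of $D$. The sums $\sum_jm^jx_j$ with $x_j\in D_j$ lie in $E_a$. They are distinct, as one sees by considering the least $j$ at which two choices differ. Therefore $|E_a|\ge T^{-O(a)}|G|^{0.9}$.

Combining the two bounds gives $s_i\le T^{O(a)}|G|^{-0.9}\le|G|^{-4/5}$, provided $C'$ is large enough. ∎

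**Lemma 6.** Suppose that $QG=0$, and let $\chi:G\times\widehat G\to\mathbb C$ be the character pairing. Let $x\in G$ and $y\in\widehat G$ be independent, with $\alpha$-spread laws. If $|f|,|g|\le1$, then
$$|\mathbb E f(x)g(y)\chi(x,y)|\le2|G|^{-\kappa}, \tag{3}$$
where $\kappa=(\alpha/Q)^{C_0}$ and $C_0=C_0(m)\ge1$.

*Proof.* Call the left side $\rho$. Let $U$ be a sum of $K$ independent copies of $x-x'$, where $x'$ is an independent copy of $x$. Define $V$ from $y$ in the same way. By Lemma 5, choose $K$ so that the laws of $U$ and $V$ both have squared norm at most $2^K|G|^{-4/5}$.

Hölder's inequality and expansion of the power give
$$\rho^{2K}\le\mathbb E_y|\mathbb E_xf(x)\chi(x,y)|^{2K}\le\mathbb E_U|\mathbb E_y\chi(U,y)|.$$
Applying Hölder again, and then Cauchy–Schwarz and Parseval, we get
$$\rho^{4K^2}\le\mathbb E\chi(U,V)\le|G|^{1/2}\cdot2^K|G|^{-4/5}.$$
So (3) holds for every $\kappa\le1/(20K^2)$. ∎

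In applications, $x$ and $y$ will be images of two independent variables on which $f$ and $g$ respectively depend. The lemma still applies, after replacing $f$ and $g$ by their conditional expectations.

## 3. A hereditary modular intersection theorem

**Proposition 7.** Let $\kappa$ be as in Lemma 6, and let $L\ge\log(4Q)$. Let $F\subseteq\mathbb Z_Q^N$ be nonempty, and let $B$ be a bilinear form with $B(x,x)=k$ for all $x\in F$. Let $\varphi$ be a function from the nonempty subsets of $F$ to $[0,M]$ that is nondecreasing under inclusion.

Then there is a nonempty $E\subseteq F$ with
$$\log(|F|/|E|)\le M+(\alpha N+4L/\kappa)\log Q$$
such that every nonempty $A\subseteq E$ has the following properties.

1. $\varphi(E)-\varphi(A)\le\log(|E|/|A|)$.
2. If $|A|\ge2^{-L}|E|$, then $B(x,y)=k$ for at least $|A|^2/(2Q)$ pairs $(x,y)\in A^2$.

*Proof.* Let $H_A$ be the subgroup generated by $A-A$. Define the subgroup
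$$\Gamma_A=\{t\in\mathbb Z_Q:\ t(B(x,y)-k)=0\text{ for all }x,y\in A\}.$$
Put $R=4L/\kappa$, and choose a nonempty $E\subseteq F$ maximising
$$\log|E|-\alpha\log|H_E|-\varphi(E)+R\log|\Gamma_E|.$$
Comparison with $F$ gives the size bound. For nonempty $A\subseteq E$, maximality gives
$$\log\frac{|E|}{|A|}\ge\alpha\log[H_E:H_A]+\big(\varphi(E)-\varphi(A)\big)+R\log[\Gamma_A:\Gamma_E]. \tag{4}$$
All three terms on the right are nonnegative, which proves property 1.

Fix $x_0\in E$ and put $H=H_E$. Applying (4) to intersections of $E$ with cosets shows that the uniform measure on $E-x_0$ is $\alpha$-spread on $H$.

Let $t\notin\Gamma_E$, and let $H_1,H_2$ be the left and right kernels of $tB$ on $H\times H$. With $\omega=e^{2\pi i/Q}$, the pairing $\omega^{tB}$ identifies $H/H_2$ with the dual of $H/H_1$. Put $d=\log[H:H_1]$.

We first show that $d$ is large. Partition $E$ according to $x+H_1$ and $B(x,x_0)$. There are at most $2^dQ$ classes. For $x,y$ in one class $A$,
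$$t(B(x,y)-k)=tB(x-y,y)=tB(x-y,y-x_0)+tB(x-y,x_0)=0.$$
Thus $t\in\Gamma_A$. Applying (4) to the largest class gives $d+\log Q\ge R$, so $d\ge3L/\kappa$.

Now let $A\subseteq E$ be any set with $|A|\ge2^{-L}|E|$. The function $\omega^{t(B(x,y)-k)}$ equals $\omega^{tB(x-x_0,y-x_0)}$ times a unimodular function of $x$ and a unimodular function of $y$. Apply Lemma 6, including the indicator of $A$ in both $f$ and $g$. This gives
$$\big|\mathbb E_{x,y\in A}\,\omega^{t(B(x,y)-k)}\big|\le2^{2L}\cdot2\cdot2^{-3L}\le\frac1{2Q}.$$
For $t\in\Gamma_E$, and in particular for $t=0$, this average equals 1. Averaging over $t\in\mathbb Z_Q$ proves property 2. ∎

**Proof of Theorem 3.** Regard the family as a set $F\subseteq\mathbb Z_m^{2n}$, and let $B((u,v),(u',v'))=\langle u,v'\rangle$. Apply Proposition 7 with
$$Q=m,\quad k=0,\quad \varphi=0,\quad L=\log(4m),\quad \alpha=n^{-1/(C_0+1)}.$$
Exactly $|E|$ pairs in $E^2$ have $B=0$, so property 2 gives $|E|\le2m$. Hence $\log|F|=O(\alpha n+\alpha^{-C_0})=O(n^{1-1/(C_0+1)})$. ∎

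## 4. Proof of Theorem 1

Take $m=2$, and fix $0<c\le1/100$ with $4cC_0\le1/8$. We show that, for large $n$, any $2^{n^{1-c/2}}$ subsets of $[n]$ include a weak Δ-system of at least $n^c$ sets of equal size. This proves the theorem with the constant $c/2$.

Identify sets with vectors in $\{0,1\}^n$. Losing a factor of at most $n+1$, pass to a subfamily $F$ of sets of a single size $k$.

For nonempty $A\subseteq F$, let $\rho(A)\le n/4$ be the *squared* radius of the smallest Euclidean ball containing $A$. Let $Q$ be a power of 2 with $n^{3c}\le Q<2n^{3c}$. Apply Proposition 7 to the inner product modulo $Q$, with
$$\alpha=n^{-c},\qquad L=n^{3/4},\qquad\varphi=\alpha\rho.$$
The loss in logarithmic size is $O((n^{1-c}+n^{7/8})\log n)$. So the resulting set $E$ has $|E|\ge2^{2L}$.

For nonempty $A\subseteq E$, put
$$\psi(A)=\log\frac{|E|}{|A|}-\frac\alpha2\big(\rho(E)-\rho(A)\big).$$
Property 1 gives
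$$0\le\alpha\big(\rho(E)-\rho(A)\big)\le\log\frac{|E|}{|A|}\le2\psi(A). \tag{5}$$
Call $A$ *stable* if no nonempty subset of $A$ has smaller $\psi$. The set $E$ is stable, with $\psi(E)=0$. Every nonempty set has a stable subset with no larger $\psi$. If $A$ is stable and $\emptyset\neq A'\subseteq A$, then
$$|A'|/|A|\le2^{-\alpha(\rho(A)-\rho(A'))/2}. \tag{6}$$

**Claim.** If $A$ is stable, then all but an $O(n^{-1/15})$ fraction of the pairs $(x,y)\in A^2$ satisfy
$$\big|\,|x-y|^2-2\rho(A)\big|\le n^{2/3}.$$

*Proof.* Translate so that the smallest ball containing $A$ is centred at the origin. Put $\rho=\rho(A)$, $w=n^{3/5}$ and $t=w/n$. By (6), at most a $2^{-\alpha w/4}$ fraction of the points $x\in A$ have $|x|^2<\rho-w/2$.

Fix any other $x\in A$. If $y\in A$ and $|x-y|^2\le2\rho-w$, then
$$|y-tx|^2=(1-t)|y|^2+t|y-x|^2-t(1-t)|x|^2\le\rho+t^2\rho-\frac{tw}2\le\rho-\frac{w^2}{4n}.$$
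By (6), these points $y$ form at most a $2^{-\alpha n^{1/5}/8}$ fraction of $A$.

Let $x,y$ be independent and uniform in $A$, and put $\xi=|x-y|^2-2\rho\ge-n/2$. We have shown that $\Pr(\xi<-w)=o(1/n)$. So the negative part of $\xi$ has mean at most $w+1$. Also
$$\mathbb E\xi=2\mathbb E|x|^2-2|\mathbb Ex|^2-2\rho\le0.$$
Hence $\mathbb E|\xi|\le2w+2$, and Markov's inequality proves the claim. ∎

We now pass to successive common neighbourhoods. Put $A_0=E$. Suppose that $0\le i\le n^{2/3}$ and that $A_i$ is stable with $\psi(A_i)\le2i\log n$. By (5), $|A_i|\ge2^{-L}|E|\ge2^L$.

By property 2, at least a $1/(2Q)$ fraction of the pairs in $A_i^2$ have $|x-y|^2=2k-2\langle x,y\rangle$ divisible by $Q$. Discard the diagonal pairs and the exceptional pairs from the claim. Since $Q\le2n^{0.03}$, at least a $1/(4Q)$ fraction of all pairs remains.

By averaging, there are $x_i\in A_i$ and a positive multiple $d_i$ of $Q$ such that $|d_i-2\rho(A_i)|\le n^{2/3}$ and the set
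$$N_i=\{y\in A_i:|x_i-y|^2=d_i\}$$
has size at least $|A_i|/(4Qn)\ge|A_i|/n^2$. Since $\rho(N_i)\le\rho(A_i)$, we have $\psi(N_i)\le\psi(A_i)+2\log n$. Let $A_{i+1}$ be a stable subset of $N_i$ with no larger $\psi$, and continue.

This produces more than $n^{2/3}$ distinct points $x_i$, with $|x_i-x_j|^2=d_i$ whenever $i<j$. By (5),
$$|d_i-2\rho(E)|\le n^{2/3}+8n^{2/3+c}\log n.$$
The $d_i$ are multiples of $Q\ge n^{3c}$, so they take only $O(n^{2/3-2c}\log n)$ values. Some value therefore occurs at least $n^c$ times. The corresponding points $x_i$ are pairwise equidistant. They represent sets of the same size, so they form a weak Δ-system. ∎

## 5. Nearly optimal mixing over $\mathbb F_2$

We now improve the bound on $K$ in Lemma 5 to $O_\eta(\alpha^{-1-\eta})$ when $G$ is a vector space over $\mathbb F_2$.

All random variables take finitely many values. We write $H$, $I$ and $\mathrm{KL}$ for entropy, mutual information and relative entropy. For each subspace $V$, fix a linear projection $\pi_V$ with kernel $V$.

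Let $d[X;Y]=H(X'+Y')-\frac12H(X)-\frac12H(Y)$, where $X',Y'$ are independent copies of $X,Y$. We quote two results from [GGMT1] about random vectors over $\mathbb F_2$.

- **Entropic PFR.** For any $X,Y$, the uniform distribution on some subspace $U$ satisfies $d[X;\mathrm{Unif}(U)]\le11d[X;Y]$.
- **Entropic Balog–Szemerédi–Gowers.** If $P=X+Y$, then
$$\mathbb E_{p\sim P}\,d[(X|P=p);(Y|P=p)]\le3I(X;Y)+2H(P)-H(X)-H(Y).$$

The last right-hand side equals $\delta:=I(X;Y)+I(X;P)+I(Y;P)$. Also,
$$d[X;\mathrm{Unif}(U)]=H(\pi_UX)+\tfrac12(\dim U-H(X))\ge\tfrac12H(\pi_UX).$$
Combining these facts, there is a subspace $U$, determined by $P$, such that
$$H(\pi_UX|P)\le22\delta,\qquad\mathbb E\dim U\le H(X)+22\delta. \tag{7}$$

### 5.1 Free vectors

In this subsection every object depends on a suppressed index $j\in\mathbb N$. Limits and asymptotic notation are taken along a fixed nonprincipal ultrafilter. Fix integers $D\ge1$ and reals $h>0$ with $h=o(D)$. Write $a\lesssim b$ for $a\le b+o(h)$, and $a\approx b$ for $a-b=o(h)$.

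We use the following definitions, where $Z$ is any random variable.

- A *vector over $Z$* is a random $X\in\mathbb F_2^D$ with $H(X|Z)=O(h)$.
- Variables $Y_1,\dots,Y_k$ are *nearly independent over $Z$* if $\sum_iH(Y_i|Z)\approx H(Y_1,\dots,Y_k|Z)$.
- A *test for $X$ over $Z$* is a random subspace $V$, coupled to $(X,Z)$ in any way, with $\mathbb E\dim V=o(D)$ and $I(X;V|Z)\approx0$.
- A vector $X$ is *free over $Z$* if $H(X|\pi_VX,V,Z)\approx0$ for every test $V$.

Whenever we introduce a new test, we sample it conditionally independently of all earlier variables, given $(X,Z)$. Its mutual information with all those variables together, given $Z$, is then $o(h)$. So conditioning on it changes their entropies over $Z$ by $o(h)$, and preserves near independence.

**Lemma 8.**

(a) Suppose that $X$ is free over $Z$ and that $I(X;T|Z)\approx0$. Let $V$ be a subspace determined by $(Z,T)$, with $\mathbb E\dim V=o(D)$. Then $\pi_VX$ is free over $(Z,T)$.

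(b) Every vector $X$ over $Z$ has a test $V$ such that $\pi_VX$ is free over $(Z,V)$.

*Proof.* (a) Let $V'$ be a test for $\pi_VX$ over $(Z,T)$. By the sampling convention, $I(X;T,V'|Z)\approx0$. So $V''=\ker(\pi_{V'}\pi_V)$ is a test for $X$ over $Z$. Therefore
$$H(\pi_VX\,|\,\pi_{V'}\pi_VX,V',T,Z)\le H(X|\pi_{V''}X,V'',Z)\approx0.$$

(b) Let $\sigma$ be the infimum of $\lim H(\pi_VX|V,Z)/h$ over all tests $V$. We first show that it is attained. Take tests $V_k$ whose limits are less than $\sigma+1/k$. At index $j$, let $V=V_k$ for the largest $k\le j$ satisfying
$$\mathbb E\dim V_k\le D/k,\qquad I(X;V_k|Z)\le h/k,\qquad H(\pi_{V_k}X|V_k,Z)\le(\sigma+1/k)h.$$
Let $V=0$ if there is no such $k$. The chosen $k$ tends to infinity along the ultrafilter, so $V$ is a test attaining $\sigma$.

Let $V'$ be a test for $\pi_VX$ over $(Z,V)$. As in (a), $V''=\ker(\pi_{V'}\pi_V)$ is a test for $X$ over $Z$, and $I(X;V,V'|Z)\approx0$. The chain rule gives
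$$H(\pi_{V''}X|V'',Z)\approx H(\pi_VX|V,Z)-H(\pi_VX\,|\,\pi_{V'}\pi_VX,V',V,Z).$$
By minimality, the last term is $o(h)$. ∎

**Lemma 9.** Let $X,Y$ be nearly independent vectors over $Z$, with $X$ free over $Z$. Then $H(X|X+Y,Z)\approx0$.

*Proof.* Call $(X,Y)$ as in the statement a *free pair*. Let $\theta\in[0,1]$ be the least constant such that every free pair, over any $Z$, satisfies
$$H(X|X+Y,Z)\lesssim\theta\big(H(X|Z)+H(Y|Z)\big). \tag{8}$$
We must prove that $\theta=0$. From now on we suppress conditioning on $Z$. Define the *deficit* of a pair to be
$$\theta(H(X)+H(Y))-H(X|X+Y).$$
It is symmetric in $X$ and $Y$.

**Step 1: four vectors.** Let $W=(W_1,W_2,W_3,W_4)$ consist of nearly independent vectors, all of whose nonempty subset sums are free. Put $S=\sum_iW_i$, and put $P_i=W_1+W_i$ for $i=2,3,4$. Then $P_2+P_3+P_4=S$. So $S$ together with any two of the $P_i$ carries the same information as the list of all pairwise sums. Let $r(W)$ be the entropy of $W$ given that list.

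We claim that, for $i=2,3,4$,
$$H(P_i|S)\lesssim\theta H(P_i,S),\qquad r(W)\lesssim\theta H(W|P_i,S). \tag{9}$$
By symmetry we may take $i=2$. The first inequality is (8) for the pair $(W_1+W_2,\,W_3+W_4)$.

For the second, apply Lemma 8(b) to $W_1$ over $P_2$, obtaining $V$, and write $\pi=\pi_V$. Then $I(W;V|P_2)\approx0$, and $(W_1,W_2,V)$ is nearly independent of $(W_3,W_4)$. Apply Lemma 8(a) with $T=W_3+W_4$ and the zero subspace. It shows that $(\pi W_1,\pi W_3)$ is a free pair over $(P_2,S,V)$. So (8) gives
$$H(\pi W_3|\pi P_3,P_2,S,V)\lesssim\theta\big(H(W_1|P_2,S)+H(W_3|P_2,S)\big)\approx\theta H(W|P_2,S).$$
Also $V$ is a test for the free vector $W_3$, so $H(W_3|\pi W_3,V)\approx0$. Since
$$r(W)=H(W_3|P_2,P_3,S)\approx H(W_3|P_2,P_3,S,V),$$
the second inequality in (9) follows.

**Step 2: near equality.** Suppose in addition that each cyclically adjacent pair $(W_i,W_{i+1})$ has deficit $\lesssim e$. By near independence,
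$$H(W|P_i,S)\gtrsim\theta H(W)-2e\qquad(i=2,4). \tag{10}$$
For $l\ne i$ we have the identity
$$H(W|P_i,S)=H(P_l|S)+r(W)-I(P_i;P_l|S).$$
By (9), $H(P_l|S)+r(W)\lesssim\theta H(W)$. Comparing with (10) gives
$$I(P_i;P_l|S)\lesssim2e\qquad\text{for all distinct }i,l\in\{2,3,4\}. \tag{11}$$
The same comparison, with $i=4$ and $l=2$, shows that both inequalities in (9) for $P_2$ are tight to within $2e+o(h)$. Using (10) once more, we obtain
$$(W_1+W_2,\,W_3+W_4)\text{ has deficit}\lesssim2e,\qquad r(W)\gtrsim\theta^2H(W)-4e. \tag{12}$$

**Step 3: eight vectors.** Suppose that $\theta>0$, and fix a small $\varepsilon>0$. By the definition of $\theta$, there is a free pair $(X,Y)$ such that $h'=H(X)+H(Y)$ has $\lim h'/h>0$ and the deficit is $\lesssim e:=\varepsilon h'$.

Any nearly independent pair $(\Xi,\Xi')$ can be extended to a *four-cycle* as follows. Sample $\Xi_1$ with the law of $\Xi$. Given $\Xi_1$, sample $\Xi_2$ and $\Xi_4$ independently from the conditional law of $\Xi'$. Given $(\Xi_2,\Xi_4)$, sample an independent copy $\Xi_3$ of $\Xi_1$. Each pair consisting of an odd-indexed and an even-indexed variable has the law of $(\Xi,\Xi')$. The four variables are nearly independent, because
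$$H(\Xi_1,\dots,\Xi_4)=2H(\Xi_1,\Xi_2,\Xi_4)-H(\Xi_2,\Xi_4)\ge2H(\Xi)+2H(\Xi')-4I(\Xi;\Xi').$$

Apply this construction to $(X,Y)$, obtaining $W_1,\dots,W_4$. Apply it again with $\Xi=(W_1,W_2)$ and $\Xi'=(W_3,W_4)$. We get eight nearly independent vectors, in four blocks of two. Any two cyclically adjacent blocks form a four-cycle of copies of $(X,Y)$.

Now apply Lemma 8(b) to each nonempty subset sum of the eight vectors in turn. Each time, replace all eight vectors by their images under $\pi_V$, and add $V$ to $Z$. By Lemma 8(a), free sums stay free, so at the end all subset sums are free. Near independence is preserved.

At each step the copies of $X$ keep their entropy up to $o(h)$, since they are free. The deficits of the copies of $(X,Y)$ grow by at most $o(h)$. Indeed, the entropies of the two vectors do not increase, while
$$H(\pi_VX|\pi_V(X+Y),V)\ge H(X|X+Y,V)-H(X|\pi_VX,V)\approx H(X|X+Y).$$

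Let $W'=(W'_1,\dots,W'_4)$ be the four resulting block sums. By (12), their cyclically adjacent pairs have deficit $\lesssim2e$. Also $H(W')\ge H(W_1')\gtrsim H(X)\gtrsim\theta h'-e$. Applying (12) to $W'$ now gives
$$r(W')\gtrsim\theta^3h'-9e. \tag{13}$$

**Step 4: the contradiction.** Use the notation of Step 1 for the four vectors in the first two blocks. Thus $P_2=W'_1$ and $S=W'_1+W'_2$.

Apply (7) to $P_2$ and $P_4$, conditionally on $S$, recalling that $P_2+P_4=P_3+S$. By (11), there is a subspace $U$, determined by $(S,P_3)$, with
$$H(\pi_UW'_1|S,P_3)\lesssim132e,\qquad\mathbb E\dim U=O(h)=o(D).$$
As $U$ is determined by the first two blocks, it is a test for $W'_3$.

Let $\Sigma$ be the list of pairwise sums of $W'$. Then
$$r(W')=H(W'_3|\Sigma)\le I(W'_3;P_3|\Sigma)+H(\pi_UW'_3|\Sigma,P_3)+H(W'_3|\pi_UW'_3,U).$$
We bound the three terms in turn.

- The first is at most $I(W';P_3|S)\approx I(P_2;P_3|S)\lesssim2e$.
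- The second is $\lesssim132e$, because $\Sigma$ includes $S$ and $W'_1+W'_3$.
- The third is $o(h)$, because $W_3'$ is free.

Together with (13), this gives $\theta^3\le143\varepsilon$, which is false for small $\varepsilon$. ∎

### 5.2 Convolution nearly doubles spreadness

Let $\Lambda\ge1$. Call a measure $\mu$ on a vector space over $\mathbb F_2$ *$(\alpha,\Lambda)$-good* if
$$H(\pi_VX)+\Lambda\,\mathrm{KL}(X\|\mu)\ge\alpha\operatorname{codim}V$$
for every random vector $X$ and every subspace $V$. We note three simple facts.

- An $\alpha$-spread measure is $(\alpha,\Lambda)$-good, since the left side is at least $\mathbb E\log(1/\mu(X+V))$.
- An $(\alpha,\Lambda)$-good measure is $(\alpha/\Lambda)$-spread. To see this, let $X$ have the law of $\mu$ conditioned on a coset of $V$.
- Goodness passes to quotients, since a law on a quotient lifts to a law with the same relative entropy.

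**Lemma 10.** For every $\eta\in(0,1)$ there is $\Lambda\ge1$ with the following property. If $0<\alpha\le1/\Lambda$ and $\mu$ is $(\alpha,\Lambda)$-good, then $\mu*\mu$ is $((2-\eta)\alpha,\Lambda)$-good.

*Proof.* Suppose that there is a counterexample for each $\Lambda=j\in\mathbb N$. Pass to the quotient by a subspace witnessing the failure. Let $D$ be the dimension of this quotient, and put $h=\alpha D=o(D)$.

Lift the witnessing law to a pair $(X,Y)$, using the conditional law of $\mu\otimes\mu$ given the sum. This preserves relative entropy. Writing $k_X=\mathrm{KL}(X\|\mu)$ and $k_Y=\mathrm{KL}(Y\|\mu)$, we get
$$H(X+Y)+\Lambda\big(k_X+k_Y+I(X;Y)\big)<(2-\eta)h. \tag{14}$$
In particular $I(X;Y)=o(h)$. Also $H(X)$ and $H(Y)$ are at most $H(X+Y)+I(X;Y)=O(h)$.

By Lemma 8(b), choose a test $V$ for $Y$ such that $\pi Y$ is free over $V$, where $\pi=\pi_V$. The sampling convention gives the exact inequality $I(X;V)\le I(X;Y)$. By Lemma 9,
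$$H(Y|X+Y,V)\le H(\pi Y|\pi X+\pi Y,V)+H(X|\pi X,V)\approx H(X|\pi X,V).$$
Consequently,
$$H(X+Y)\ge H(X,Y|V)-H(Y|X+Y,V)\gtrsim H(Y)+H(\pi X|V).$$

Goodness gives $H(Y)\ge h-\Lambda k_Y$. Applying goodness to $X$ conditioned on each value of $V$, and averaging, gives
$$H(\pi X|V)\ge\alpha(D-\mathbb E\dim V)-\Lambda\big(k_X+I(X;V)\big).$$
Thus the left side of (14) is at least $2h-o(h)$, a contradiction. ∎

**Corollary 11.** For every $\eta>0$ there is $c_\eta\in(0,1]$ such that, for vector spaces $G$ over $\mathbb F_2$, inequality (3) holds with $\kappa=c_\eta\alpha^{2+\eta}$.

*Proof.* Choose $\eta'\in(0,1)$ with $1/\log(2-\eta')\le1+\eta/2$, and let $\Lambda$ be given by Lemma 10 for $\eta'$. Starting with an $\alpha$-spread measure $\mu$, apply that lemma until the goodness parameter exceeds $1/\Lambda$. This shows that $\mu^{*K_1}$ is $\Lambda^{-2}$-spread for some $K_1\le2\alpha^{-1-\eta/2}$.

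Every measure on $G$ is symmetric. Applying Lemma 5 to $\mu^{*K_1}$ therefore gives (2) for $\mu$, with $K=O_\eta(\alpha^{-1-\eta/2})$. The proof of Lemma 6 then gives (3) for every $\kappa\le1/(20K^2)$. ∎

## 6. Proof of Theorem 2

Define the *bias* of a matrix $M$ over $\mathbb F_2$ to be $|\mathbb E_{i,j}(-1)^{M_{ij}}|$. Say that passing to a submatrix *costs* $t$ if it keeps at least a $2^{-t}$ fraction of the rows and of the columns. Put $\beta=1-1/(2+\eta)$, so that $1/2\le\beta\le1/2+\eta$.

**Claim.** Suppose that $M$ has rank at most $r$ and bias at least $2^{-\ell}$, where $r>0$ and $\ell\ge1$. At cost $O_\eta(r^\beta\ell^{1-\beta})$, we can pass either to a constant submatrix, or to a submatrix of rank at most $r/2$ and bias at least $2^{-\ell-1}$.

*Proof.* Write $M_{ij}=\langle u_i,v_j\rangle$ with $u_i,v_j\in\mathbb F_2^{\lfloor r\rfloor}$. If $r\le10\ell/c_\eta$, keep the rows with the most popular $u_i$ and the columns with the most popular $v_j$. This gives a constant submatrix at cost $r=O_\eta(r^\beta\ell^{1-\beta})$.

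Otherwise, choose $\alpha\in(0,1)$ so that $\kappa=c_\eta\alpha^{2+\eta}=10\ell/r$. Given a nonempty set $R$ of rows, choose a coset $x+V$ maximising
$$|\{i\in R:u_i\in x+V\}|\cdot|V|^{-\alpha}.$$
The rows counted here form a *piece* of size at least $2^{-\alpha r}|R|$. By maximality, for $i$ uniform in this piece, the law of $u_i-x$ is $\alpha$-spread on $V$.

Remove pieces repeatedly until less than a $2^{-\ell-2}$ fraction of the rows remains. Do the same for the columns. Each piece has density at least $2^{-\alpha r-\ell-2}$. The leftover rows and columns contain at most a $2^{-\ell-1}$ fraction of the entries. So some row piece and some column piece form a submatrix $M'$ of bias at least $2^{-\ell-1}$. Its cost is $\alpha r+\ell+2=O_\eta(r^\beta\ell^{1-\beta})$.

Let $x+V$ and $y+V'$ be the corresponding cosets. Let $d$ be the rank of the inner product on $V\times V'$. The entries of $M'$ have the form
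$$\langle u_i-x,v_j-y\rangle+f(i)+g(j),$$
so $M'$ has rank at most $d+2$. Apply Corollary 11 to the quotients of $V$ and $V'$ by the left and right kernels of the inner product. This gives $2^{-\ell-1}\le2\cdot2^{-\kappa d}$. Hence $d+2\le5\ell/\kappa=r/2$. ∎

Start with the matrix $(\langle a,b\rangle)_{a\in A,\,b\in B}$. In round $i=0,1,\dots$, apply the claim with $r=n2^{-i}$ and $\ell=L+i\le(i+1)L$. The process ends with a constant submatrix, at total cost at most
$$O_\eta\Big(n^\beta L^{1-\beta}\sum_{i\ge0}(i+1)2^{-\beta i}\Big)=O_\eta\big(\sqrt{nL}\,(n/L)^\eta\big).$$
This proves Theorem 2. ∎

## References

[ALWZ] R. Alweiss, S. Lovett, K. Wu and J. Zhang, Improved bounds for the sunflower lemma, *Ann. of Math.* 194 (2021).

[BDL] A. Bhowmick, Z. Dvir and S. Lovett, New bounds for matching vector families, *SIAM J. Comput.* 43 (2014).

[BG] J. Bourgain and A. Gamburd, Uniform expansion bounds for Cayley graphs of $SL_2(\mathbb F_p)$, *Ann. of Math.* 167 (2008).

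[BHL] M. Bucić, F. He and H. Lee, Proof of the Erdős–Szemerédi sunflower conjecture, arXiv:2610.26686.

[BLR] E. Ben-Sasson, S. Lovett and N. Ron-Zewi, An additive combinatorics approach relating rank to communication complexity, *J. ACM* 61 (2014).

[Bo] J. Bourgain, More on the sum-product phenomenon in prime fields and its applications, *Int. J. Number Theory* 1 (2005).

[BR] E. Ben-Sasson and N. Ron-Zewi, From affine to two-source extractors via approximate duality, *SIAM J. Comput.* 44 (2015).

[Bu] B. Bukh, Sums of dilates, *Combin. Probab. Comput.* 17 (2008).

[Ch] F. Chung, Open problems of Paul Erdős in graph theory, *J. Graph Theory* 25 (1997).

[Co] A. Cohen, Moderate-doubling sets in $\mathbb F_2^n$ intersect subspaces, arXiv:2512.19884.

[ES] P. Erdős and E. Szemerédi, Combinatorial properties of systems of sets, *J. Combin. Theory Ser. A* 24 (1978), 308–313.

[FR] P. Frankl and V. Rödl, Forbidden intersections, *Trans. Amer. Math. Soc.* 300 (1987).

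[GGMT1] W. T. Gowers, B. Green, F. Manners and T. Tao, On a conjecture of Marton, *Ann. of Math.* 201 (2025).

[GGMT2] W. T. Gowers, B. Green, F. Manners and T. Tao, Marton's conjecture in abelian groups with bounded torsion, arXiv:2404.02244.

[KL] P. Keevash and E. Long, Frankl–Rödl type theorems for codes and permutations, *Trans. Amer. Math. Soc.* 369 (2017).

[KR] A. V. Kostochka and V. Rödl, On large systems of sets with no large weak Δ-subsystems, *Combinatorica* 18 (1998).

[Lo] S. Lovett, Recent advances on the log-rank conjecture in communication complexity, *Bull. EATCS* 112 (2014).

[MV] Improved subexponential upper bounds for 3-restricted matching vector families, arXiv:2608.27859.

[N] E. Naslund, Upper bounds for families without weak Δ-systems, arXiv:2203.13370.

[SSV] B. Sudakov, E. Szemerédi and V. Vu, On a question of Erdős and Moser, *Duke Math. J.* 129 (2005).

[TV] T. Tao and V. Vu, *Additive Combinatorics*, Cambridge University Press, 2006.
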